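\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[noend]{algpseudocode}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lemm}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{nota}[equation]{Notation}
\newtheorem{algo}[equation]{Algorithm}

\newcommand\AAA{\mathcal{A}}
\newcommand\BBB{\mathcal{B}}
\newcommand\RRR{\mathcal{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\pc{\,\vert\,}
\DeclareMathOperator\hd{hd}
\DeclareMathOperator\nf{nf}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\diam{diam}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title{Finite complete rewriting systems for cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
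Greedy normal forms of Garside type are a source of finite complete rewriting systems, but these systems often present a groupoid with several objects rather than a group. We show how to remove the extra objects in the case of CAT(0) cube complexes. It follows that every group acting properly and cocompactly on a CAT(0) cube complex admits a finite complete rewriting system, in which all left-hand sides have length two. The group need not be virtually special, residually finite, or torsion-free.
\end{abstract}

\maketitle

In 1998, Niblo and Reeves~\cite{NR} proved that a group acting properly and cocompactly on a CAT(0) cube complex, hereafter called a \emph{cubulated} group, is biautomatic. Their normal cube paths advance at each step as far as one cube permits, and so they resemble the greedy decompositions of Garside theory. The mechanism behind the latter is set out by Dehornoy and Gebhardt in~\cite{DG}: each entry is the largest possible head of what remains, and a domino rule makes it possible to work with two consecutive entries at a time. In good cases this yields a finite complete rewriting system~\cite{HM2,DGu}. However, normal cube paths live in a groupoid with one object for each orbit of vertices, and no general method is known for transferring a rewriting system from a groupoid to its vertex group. The same difficulty underlies the old question of whether admitting a finite complete rewriting system passes to subgroups of finite index. The property passes to overgroups of finite index~\cite{GS}, whereas, for a subgroup, Pride and Wang~\cite{PW} obtain it only after adding a free factor. Systems have therefore been constructed family by family: for right-angled Artin and Coxeter groups and other graph products~\cite{HM1}, for many $3$-manifold groups~\cite{HS} and, in the recent work of Gray and Linton on graphs of free groups~\cite{GL}, for classes of free-by-cyclic, one-relator and $3$-manifold groups. Further examples are listed in~\cite{BHH}. To our knowledge, the question has remained open for cubulated groups, and even for the subgroups of finite index in right-angled Artin groups.

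Here we prove that \emph{every cubulated group admits a finite complete rewriting system} (Proposition~\ref{P:Main}). We keep the scheme of~\cite{DG}, namely a head, a domino rule, and a normalization of pairs. As the true head of an element usually ends outside the orbit of the base vertex, we replace it with a nearby group element that encodes it. Replacing a distant point with a close one that looks the same is in the spirit of Cannon's cone types~\cite{Can}, and the room needed for encoding comes from the rank rigidity theory of Caprace and Sageev~\cite{CS}. The main difficulty is termination: each replacement introduces a bounded error and, along a flat, such errors could add up indefinitely. The encoding is designed to prevent this.

There are five sections. Section~\ref{S:Context} gathers the background on rewriting systems and cube complexes. The next three sections treat one type of action, called branching: we construct the encoding in Section~\ref{S:Encode}, derive normal decompositions and rewriting rules in Section~\ref{S:Normal}, and prove termination in Section~\ref{S:Term}. In Section~\ref{S:General}, an induction on the dimension reduces arbitrary cubulated groups to the branching case.

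\section{The general context}
\label{S:Context}

This section fixes terminology and records elementary facts about rewriting systems (Subsection~\ref{SS:Rew}), cube complexes (Subsection~\ref{SS:Cube}), and greedy steps (Subsection~\ref{SS:Greedy}). None of this material is claimed to be new.

\subsection{Rewriting systems}
\label{SS:Rew}

We denote concatenation of words by a vertical bar, and the empty word by~$\varepsilon$. A \emph{rewriting system} on an alphabet is a set of rules $\ell\to\ell'$, where $\ell,\ell'$ are words. A \emph{step} replaces one occurrence of~$\ell$ in a word with~$\ell'$, and a word is \emph{irreducible} if no step applies to it. The system is \emph{terminating} if there is no infinite sequence of steps. It is \emph{complete} if, in addition, each element of the monoid it presents is represented by only one irreducible word.

\begin{defi}
A \emph{local system} for a group~$G$ is a complete rewriting system with finitely many letters and rules that presents~$G$ as a monoid and whose left-hand sides all have length two.
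\end{defi}

We use the following standard criterion. Assume that the letters generate~$G$ as a monoid, that the rules hold in~$G$, that the system is terminating, and that distinct irreducible words represent distinct elements of~$G$. Then the system is complete and presents~$G$.

The next construction goes back to Groves and Smith~\cite{GS}. Assume that $N$ is a subgroup of~$G$ with a local system~$\RRR_N$ on an alphabet~$\BBB$, and write $\nu(h)$ for the irreducible word representing an element~$h$ of~$N$. Let $\AAA$ be a finite subset of $G\setminus N$ such that the cosets~$aN$ with $a$ in~$\AAA$ are pairwise distinct and $N\AAA\subseteq\AAA N$ holds. We define $\RRR_0$ to consist of~$\RRR_N$ and the rules
\begin{equation}
\label{E:Sort}
b\pc a\to a'\pc\nu(h)\qquad\text{for $b\in\BBB$, $a,a'\in\AAA$, $h\in N$ satisfying $ba=a'h$.}
\end{equation}
The $\RRR_0$-irreducible words are the words $a_1\pc\cdots\pc a_n\pc\nu(h)$ with all~$a_i$ in~$\AAA$.

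\begin{lemm}
\label{L:Sort}
There is no infinite sequence of words in which each word comes from the previous one by an $\RRR_0$-step or by erasing the last letter.
\end{lemm}

\begin{proof}
Every terminating system has the stated property: keeping the erased letters as a suffix shows that such a sequence contains finitely many steps, and hence finitely many erasures. In particular $\RRR_N$ has the property, and it suffices to show that $\RRR_0$ is terminating. Write a word as $\beta_0\pc a_1\pc\beta_1\pc\cdots\pc a_n\pc\beta_n$, where the~$\beta_i$ are $\BBB$-words. An $\RRR_0$-step preserves~$n$ and, for some~$i$, it preserves $\beta_0,\dots,\beta_{i-1}$ and either applies an $\RRR_N$-step to~$\beta_i$ or erases its last letter. By induction on~$i$, each~$\beta_i$ changes finitely many times.
\end{proof}

\begin{lemm}
\label{L:Ext}
Assume that $N$ admits a local system. Then so do $N\times\ZZ$ and every group containing~$N$ with finite index. In particular, finite groups admit local systems.
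\end{lemm}

\begin{proof}
For $N\times\langle z\rangle$, take $\AAA=\{z,z^{-1}\}$ and add $z\pc z^{-1}\to\varepsilon$ and $z^{-1}\pc z\to\varepsilon$ to~$\RRR_0$. For an overgroup of finite index, let $\AAA$ represent all nontrivial cosets, and rewrite each word $a\pc a'$ into the equivalent word of the form $a''\pc\nu(h)$ or~$\nu(h)$. In both cases the new rules decrease the number of $\AAA$-letters, which $\RRR_0$ preserves, so the criterion applies.
\end{proof}

\subsection{Cube complexes}
\label{SS:Cube}

We refer to~\cite{Sag,Che,CS} for the basic theory. All CAT(0) cube complexes are locally finite and finite-dimensional, all actions are by automorphisms, and we identify a complex~$X$ with its set of vertices. A hyperplane splits~$X$ into two \emph{half-spaces} $H$ and~$H^c$, and the pair $\{H,H^c\}$ is called a \emph{wall}. A wall \emph{cuts} a set if that set meets both sides. The edge distance $d_1(x,y)$ is the number of walls separating~$x$ from~$y$.

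A set is \emph{convex} if it is an intersection of half-spaces; convex sets are always assumed to be nonempty. The smallest convex set containing $x$ and~$y$ is the \emph{interval} $I(x,y)$, which consists of the vertices~$z$ satisfying $d_1(x,z)+d_1(z,y)=d_1(x,y)$. For $C$ convex, every vertex~$x$ has a \emph{gate} $\pi_C(x)$ in~$C$, and the walls separating~$x$ from~$\pi_C(x)$ are exactly those separating~$x$ from~$C$. Hence $\pi_C(x)$ lies in $I(c,x)$ for every~$c$ in~$C$, and the walls separating $\pi_C(x)$ from $\pi_C(y)$ are those that cut~$C$ and separate~$x$ from~$y$.

We mainly use another distance. Let $d(x,y)$ be the maximal length~$k$ of a chain of half-spaces $H_1\subsetneq\dots\subsetneq H_k$ with $y\in H_1$ and $x\notin H_k$. A third vertex splits such a chain into two parts, so $d$ is a distance. We have $d\le d_1\le(\dim X)\,d$, and $z\in I(x,y)$ implies $d(x,z)\le d(x,y)$. Unless stated otherwise, distances, diameters, neighbourhoods, and the closed balls $B(x,k)$ refer to~$d$. Balls are finite.

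\begin{lemm}
\label{L:Convex}
Assume that $C$ is convex.

{\rm(i)} The map $\pi_C$ does not increase distances.

{\rm(ii)} The number $d(x,C)$ is the maximal length~$k$ of a chain of half-spaces $H_1\subsetneq\dots\subsetneq H_k$ with $C\subseteq H_1$ and $x\notin H_k$.

{\rm(iii)} For every integer $k\ge0$, the set $\{x\mid d(x,C)\le k\}$ is convex.
\end{lemm}

\begin{proof}
Point~(i) follows from the description of the walls separating two gates. In~(ii), the maximal length is at most $d(x,c)$ for every~$c$ in~$C$, with equality for $c=\pi_C(x)$. By~(ii), the set in~(iii) is the intersection of the last terms of all chains of length $k+1$ whose first term includes~$C$.
\end{proof}

\subsection{Greedy steps}
\label{SS:Greedy}

Say that $(x,z)$ divides $(x,y)$ if $z$ lies in $I(x,y)$. Among the divisors of $(x,y)$ with $d(x,z)\le K$, there is a greatest one, given by the gate of~$y$ in $B(x,K)$. This is the counterpart of the first entry in a greedy decomposition. Its main property is as follows.

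\begin{lemm}
\label{L:Greedy}
Assume that $z$ is the gate of~$y$ in $B(x,K)$, with $K$ an integer. Then, for every convex set~$C$, we have
\begin{equation}
\label{E:Greedy}
d(z,C)\le\max\bigl(d(y,C),\,d(x,C)-K\bigr).
\end{equation}
If $d(x,y)\ge K$ holds, then we have $d(x,z)=K$ and $d(z,y)=d(x,y)-K$.
\end{lemm}

\begin{proof}
Put $k=d(z,C)$ and assume $k>d(y,C)$. Take a chain $C\subseteq H_1\subsetneq\dots\subsetneq H_k$ with $z\notin H_k$. Then $y$ lies in~$H_k$. So the wall of~$H_k$ separates~$y$ from its gate, and $H_k$ misses $B(x,K)$. Hence there is a chain of $K+1$ half-spaces that include~$H_k$ and do not contain~$x$. Placing it after $H_1,\dots,H_{k-1}$ gives $d(x,C)\ge k+K$. The last statement follows from the case $C=\{y\}$ and the triangle inequality.
\end{proof}

\begin{exam}
In the square tiling~$\ZZ^2$, the distance~$d$ is the $\ell^\infty$-distance, and the gate in $B(0,K)$ is obtained by truncating both coordinates to $[-K,K]$. Let $G$ consist of the translations $(i,j)$ with $i+j$ even. For $K\ge1$, choose $j$ in $\{0,1\}$ with $K+j$ odd. Then the head of the element $(K+1,j)$ of~$G$ is $(K,j)$, which is not in~$G$. So, even in this easy case, no choice of~$K$ keeps the heads inside the orbit.
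\end{exam}

\section{Encoding heads, branching case}
\label{S:Encode}

We now construct a map $E\colon X\to X$ with finite image. For $v$ in the acting group, the translate of~$E$ by~$v$ will specify which vertex the element~$v$ stands for, depending on where it is seen from. We introduce the relevant actions in Subsection~\ref{SS:Branch} and construct~$E$ in Subsection~\ref{SS:Switch}.

\subsection{Branching actions}
\label{SS:Branch}

Following Behrstock and Charney~\cite{BC}, we call two disjoint half-spaces $H,H'$ \emph{strongly separated} if no wall cuts both. Then $\pi_H(H')$ is a single vertex, which we call the \emph{bridge vertex} of $(H,H')$. It lies in $I(x,y)$ for all $x$ in~$H$ and $y$ in~$H'$. Therefore:
\begin{equation}
\label{E:Bridge}
\text{a convex set that meets both $H$ and $H'$ contains their bridge vertex.}
\end{equation}

\begin{defi}
\label{D:Branch}
An action of a group~$G$ on~$X$ is \emph{branching} if it has finitely many orbits of vertices and there exist a half-space~$H_0$ and an element~$\tau$ of~$G$ such that, putting $H_i=\tau^iH_0$,

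(i) we have $H_1\subsetneq H_0$, and $H_0^c$ and $H_1$ are strongly separated;

(ii) the set $H_0\setminus H_3$ includes a $G$-translate of~$H_0$ and a $G$-translate of~$H_0^c$.
\end{defi}

Vertex stabilizers are allowed to be infinite. Until the end of Section~\ref{S:Term}, we fix a branching action together with $H_0$ and~$\tau$. As two vertices are separated by finitely many walls, the sets $H_i\setminus H_{i+1}$ with $i$ in~$\ZZ$ partition~$X$.

\begin{lemm}
\label{L:Contract}
For $x$ in~$X$ and $m$ in~$\ZZ$, there is a finite set~$Q$ such that $d(\pi_B(x),\pi_B(\tau^mx))\le5\,d(x,\tau x)$ holds for every convex set~$B$ that misses~$Q$.
\end{lemm}

\begin{proof}
Exchanging $x$ and $\tau^mx$ if needed, we assume $m\ge0$. Let $j$ satisfy $x\in H_j\setminus H_{j+1}$, put $x_i=\tau^{i-j}x$, and let $Q$ consist of the bridge vertices of $(H_i^c,H_{i+1})$ for $j\le i\le j+m+3$. Call $i$ in $\{j,\dots,j+m-1\}$ active if $x_i$ and $x_{i+1}$ have different gates in~$B$. In this case, some wall cuts both~$B$ and $H_i\setminus H_{i+2}$. That wall cuts neither $H_{i-1}^c$ nor~$H_{i+3}$, so $B$ meets $H_{i-1}$ and~$H_{i+3}^c$. If $i$ and~$i'$ were active with $i'\ge i+5$, then $B$ would meet $H_{i+3}^c$ and~$H_{i+4}$, contradicting~\eqref{E:Bridge}. So at most five indices are active, and each contributes at most $d(x,\tau x)$.
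\end{proof}

\subsection{Switches}
\label{SS:Switch}

The group~$G$ acts on maps $e\colon X\to X$ by $(g\cdot e)(x)=g\,e(g^{-1}x)$.

\begin{defi}
A \emph{switch} is a map $e\colon X\to X$ that either is constant, or sends some half-space~$H$ to one vertex of~$H$ and $H^c$ to one vertex of~$H^c$. In the second case, $\{H,H^c\}$ is the \emph{wall} of~$e$. The \emph{width} of~$e$ is the diameter of its image~$\im e$.
\end{defi}

There are finitely many $G$-orbits of switches of a given width. If $e$ is a switch and $B$ is convex, then $\pi_Be\pi_B$ is a switch whose width is at most that of~$e$: it has the same wall as~$e$ if this wall exists and cuts~$B$, and it is constant otherwise.

The map~$E$ will contain a copy of every narrow switch and yet, seen from a distance, look like one narrow switch.

\begin{prop}
\label{P:Encode}
There exist a vertex~$o$, positive integers $r,\rho,D$, a finite nonempty family $(U_t)_{t\in T}$ of pairwise disjoint half-spaces not containing~$o$, and switches $(e_t)_{t\in T}$ of width at most~$\rho$ such that the ball $Z=B(o,D)$ and the map
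\[
E(x)=\begin{cases}e_t(x)&\text{if $x$ lies in $U_t$,}\\ o&\text{if $x$ lies in no $U_t$}\end{cases}
\]
have the following properties.

{\rm(i)} The ball $Z$ includes the $\rho$-neighbourhood of each $\im e_t$, and the walls of all~$U_t$ and of all nonconstant~$e_t$ cut~$Z$.

{\rm(ii)} If $B$ is convex and misses~$Z$, then $\pi_BE\pi_B$ is a switch of width at most~$r$.

{\rm(iii)} If $B$ is convex and misses~$Z$, and $s$ is a vertex with $\diam(\{s\}\cup\im e_t)\le\rho$ for some~$t$, then we have $\diam(\{\pi_B(s)\}\cup\im(\pi_BE\pi_B))\le\rho$.

{\rm(iv)} If $e$ is a switch of width at most~$r$ and $C$ is a convex set at distance more than~$2D$ from $\im e$, there exist $v$ in~$G$ and $t$ in~$T$ satisfying $v\cdot e_t=e$ and $C\subseteq vU_t$.
\end{prop}

The bound~$\rho$ is the same in the hypothesis and the conclusion of~(iii). This is what will keep errors from accumulating.

\begin{proof}
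We choose the data in the order $r,T,U_t,o,\rho,e_t,D$. Let $r$ be the number of walls separating $H_{-2}^c$ from~$H_2$. Let $\Sigma$ be a set of representatives for the $G$-orbits of switches of width at most~$r$, and put $T=\Sigma\times\{+,-\}$. For each~$t$, we choose $\gamma_t$ in~$G$ and put
\[
U_t^i=\gamma_tH_i\ \text{ for $t=(e,+)$},\qquad U_t^i=\gamma_tH_{-i}^c\ \text{ for $t=(e,-)$}.
\]
By Definition~\ref{D:Branch}(ii), the choice can be made so that the half-spaces~$U_t^{-2}$ lie in pairwise distinct sets $H_{3j}\setminus H_{3j+3}$ with $j\ge0$. Put $U_t=U_t^0$, and choose~$o$ in~$H_0^c$. For both signs, the sequence $(U_t^i)_i$ is decreasing, $(U_t^i)^c$ and $U_t^{i+1}$ are strongly separated, and exactly $r$ walls separate $(U_t^{-2})^c$ from~$U_t^2$.

Let $P$ consist of~$o$ and the vertices of all sets $\gamma_t\im e$ with $t=(e,\pm)$. Let $\kappa$ be the maximum of $d(x,\tau x)$ for $x$ in $\im e$ and $e$ in~$\Sigma$, and put $\rho=\diam P+10\kappa$. Choose $m\ge1$ so that $H_{2-m}\setminus H_{m-2}$ includes the $\rho$-neighbourhood of $\im e$ for every~$e$ in~$\Sigma$. For $t=(e,\pm)$, put
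\[
e_t=(\gamma_t\tau^{\pm m})\cdot e.
\]
Then $e_t$ has width at most $\min(r,\rho)$, and $U_t^2$ includes the $\rho$-neighbourhood of $\im e_t$. For $t\ne t'$, the half-spaces $U_t$ and~$U_{t'}$ are strongly separated, since $U_{t'}$ lies in $(U_t^{-1})^c$. Finally, choose~$D$ so that $Z$ contains the following finitely many vertices:
\begin{itemize}
\item those in the $\rho$-neighbourhoods of the sets $\im e_t$;
\item the bridge vertices of $((U_t^{-1})^c,U_t)$, of $(U_t^c,U_t^1)$, and of $(U_t,U_{t'})$ for $t\ne t'$;
\item those of $\gamma_tQ$ for $t=(e,\pm)$ and $x$ in $\im e$, where $Q$ is given by Lemma~\ref{L:Contract} for~$x$ and~$\pm m$;
\item the vertices $\gamma_t\tau^mb$ for $t=(e,+)$, where $b$ is the bridge vertex of $(H_{-m}^c,H_m)$.
\end{itemize}

(i) The first claim holds by construction. The wall of~$U_t$ separates~$o$ from $\im e_t$, and the wall of~$e_t$ cuts $\im e_t$.

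(ii) Write $\pi$ for~$\pi_B$. By~\eqref{E:Bridge}, the set~$B$ meets at most one~$U_t$. If it meets none, $\pi E\pi$ is constant. If it is included in~$U_t$, then $\pi E\pi$ is the switch $\pi e_t\pi$. Assume now that $B$ meets both $U_t$ and~$U_t^c$. By~\eqref{E:Bridge}, it is included in $U_t^{-1}\setminus U_t^1$. Hence a wall that cuts~$B$ cuts neither $U_t^2$ nor~$(U_t^{-2})^c$. In particular, the wall of~$e_t$, if any, does not cut~$B$, so $e_t$ takes only one value~$y$ on~$B$, and $y$ lies in~$U_t^2$. As $\pi$ preserves both sides of the wall of~$U_t$, the map $\pi E\pi$ sends $U_t$ to $\pi(y)\in U_t$ and $U_t^c$ to $\pi(o)\in U_t^c$, so it is a switch. A wall separating its two values cuts~$B$ and separates~$y$ from~$o$, hence it separates $U_t^2$ from~$(U_t^{-2})^c$. So the width is at most~$r$.

(iii) If $B$ is included in~$U_t$, the set under consideration lies in $\pi(\{s\}\cup\im e_t)$, and Lemma~\ref{L:Convex}(i) applies. Otherwise, $B$ misses~$U_t^1$ by~\eqref{E:Bridge}. Then no wall cuts both~$B$ and~$U_t^2$, so $\pi$ is constant on~$U_t^2$, which includes $\{s\}\cup\im e_t$. Hence the set under consideration lies in $\pi(P')$, where $P'$ is $\{o\}\cup\bigcup_{t'}\im e_{t'}$. By Lemma~\ref{L:Contract}, applied to the convex sets $\gamma_{t'}^{-1}B$, each vertex of $\pi(P')$ is within~$5\kappa$ of~$\pi(P)$. So $\pi(P')$ has diameter at most $\diam P+10\kappa=\rho$.

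(iv) After a translation, we may assume that $e$ lies in~$\Sigma$. For $t_\pm=(e,\pm)$, put $v_\pm=(\gamma_{t_\pm}\tau^{\pm m})^{-1}$. Then we have $v_\pm\cdot e_{t_\pm}=e$, and the complements of $v_+U_{t_+}$ and $v_-U_{t_-}$ are $H_{-m}^c$ and~$H_m$, respectively. The ball $v_+Z$ contains~$b$ and includes $\im e$, so $b$ is not in~$C$. By~\eqref{E:Bridge}, the set~$C$ misses $H_{-m}^c$ or~$H_m$.
\end{proof}

\section{Computing normal decompositions, branching case}
\label{S:Normal}

With the map~$E$ at hand, we define substitutes for heads that do belong to the group (Subsection~\ref{SS:Relay}), prove a domino rule for them (Subsection~\ref{SS:Domino}), and write down the rewriting system (Subsection~\ref{SS:Rules}).

\subsection{Views and relays}
\label{SS:Relay}

\begin{nota}
We fix data as in Proposition~\ref{P:Encode}, and put $K=20D$ and $L=30D$. For $u,w$ in~$G$, we put $d(u,w)=d(uo,wo)$ and $\Vert w\Vert=d(1,w)$. We write $B_u$ for $B(uo,K)$ and $\pi_u$ for its gate map. We denote by~$N$ the pointwise stabilizer of~$Z$ in~$G$.
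\end{nota}

The group~$N$ has finite index in the stabilizer of~$o$. A wall that cuts the convex set~$Z$ is dual to an edge of~$Z$, so $N$ preserves both of its sides. Hence $N$ fixes each~$U_t$, each~$e_t$, and~$E$.

\begin{defi}
For $u,w$ in~$G$, the \emph{view} of~$w$ from~$u$ is the map
\[
V(u,w)=\pi_u\circ(w\cdot E)\circ\pi_u.
\]
An element~$v$ of~$G$ is a \emph{relay} for $(u,w)$ if we have $d(u,w)>L$ and, for some~$t$, we have $v\cdot e_t=V(u,w)$ and $B(uo,10D)\subseteq vU_t$.
\end{defi}

These notions are compatible with left-translation, and they only depend on the cosets $uN$, $vN$, $wN$.

\begin{lemm}
\label{L:Relay}
Assume $d(u,w)>L$. Then $(u,w)$ admits a relay. Every relay~$v$ satisfies $d(vo,\pi_u(wo))\le2D$ and $19D\le d(u,v)\le21D$ and, for every convex set~$C$,
\begin{equation}
\label{E:Relay}
d(vo,C)\le\max\bigl(d(wo,C),\,d(uo,C)-K\bigr)+2D.
\end{equation}
In particular, we have $0<d(v,w)\le d(u,w)-18D$.
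\end{lemm}

\begin{proof}
The ball~$B_u$ misses~$wZ$, so $V(u,w)$ is a switch of width at most~$r$ by Proposition~\ref{P:Encode}(ii). Its values lie in $\pi_u(wZ)$. Hence they are within~$D$ of $\pi_u(wo)$ and, by Lemma~\ref{L:Greedy}, at distance exactly~$K$ from~$uo$. Proposition~\ref{P:Encode}(iv), with $C=B(uo,10D)$, now provides a relay. For every relay~$v$, the values of $V(u,w)$ lie in~$vZ$, which gives the first two estimates. Then \eqref{E:Relay} follows from~\eqref{E:Greedy}. The last claim follows from $d(u,v)<d(u,w)$ and from the case $C=\{wo\}$.
\end{proof}

\subsection{A domino rule}
\label{SS:Domino}

In Garside theory, the head of a product is unchanged when the second factor is replaced with its own head; this is the role of the first domino rule in~\cite{DG}. In a group, cancellation has to be excluded first.

\begin{defi}
A triple $(p,u,w)$ in~$G$ is \emph{straight} if every half-space that meets both $B_p$ and~$wZ$ also meets $B(uo,5D)$.
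\end{defi}

\begin{lemm}[domino rule]
\label{L:Domino}
Assume that $(p,u,w)$ is straight and $v$ is a relay for $(u,w)$. Then we have $V(p,v)=V(p,w)$.
\end{lemm}

\begin{proof}
Let $t$ be as in the definition of a relay, and put $J=vU_t^c$. We first show that $J$ misses~$B_p$. We have $vo\in J$ and $d(uo,J)>10D$, so there is a chain $J\subseteq J_1\subsetneq\dots\subsetneq J_{10D+1}$ of half-spaces not containing~$uo$. Put $J'=J_{2D+1}$. Then we have $d(uo,J')>8D$. If $J$ met~$B_p$, straightness would imply $wo\notin J'$. The vertex $\pi_u(wo)$, which lies in $I(uo,wo)$, would then be outside~$J'$, hence at distance more than~$2D$ from~$vo$. This contradicts Lemma~\ref{L:Relay}.

So $B_p$ is included in~$vU_t$, and $v\cdot E$ coincides with $\pi_u\circ(w\cdot E)\circ\pi_u$ on~$B_p$. It remains to remove the two occurrences of~$\pi_u$.

Let $x$ lie in~$B_p$. If a wall cutting~$wZ$ separated~$x$ from~$\pi_u(x)$, then its side containing~$x$ would meet $B_p$ and~$wZ$ and miss~$B_u$, contradicting straightness. By Proposition~\ref{P:Encode}(i), we deduce $(w\cdot E)(\pi_u(x))=(w\cdot E)(x)$.

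Let $y$ be this common value, a vertex of~$wZ$. If a wall cutting~$B_p$ separated~$y$ from~$\pi_u(y)$, then its side containing~$y$ would again meet $B_p$ and~$wZ$ and miss~$B_u$. So we have $\pi_p(\pi_u(y))=\pi_p(y)$. Thus $\pi_p\circ(v\cdot E)$ and $\pi_p\circ(w\cdot E)$ coincide on~$B_p$.
\end{proof}

\subsection{The rewriting system}
\label{SS:Rules}

We assume from now until the end of Section~\ref{S:Term} that $N$ admits a local system, and we use the notation of Subsection~\ref{SS:Rew}. Let $\AAA$ consist of one representative for each coset $gN$ with $\Vert g\Vert\le L$ and $g\notin N$. Then $\AAA$ is finite and satisfies $N\AAA\subseteq\AAA N$, so $\RRR_0$ is defined.

For $\Vert g\Vert>L$, the set of relays for $(1,g)$ depends only on $V(1,g)$ and, by Lemma~\ref{L:Relay}, it meets~$\AAA$. We choose such a relay $\hd(g)$ in~$\AAA$, the choice \emph{depending only on} $V(1,g)$. In particular, $\hd(g)$ depends only on~$gN$.

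\begin{algo}[\bf Normal decomposition]
\label{A:Normal}
\leavevmode
\begin{algorithmic}[1]
\Statex \textbf{Context:} The subgroup~$N$, the set~$\AAA$, and the maps $\nu$ and $\hd$
\Statex \textbf{Input:} An element~$g$ of~$G$
\Statex \textbf{Output:} A word $\nf(g)$ on $\AAA\cup\BBB$ that represents~$g$
\State $\omega:=\varepsilon$
\While{$\Vert g\Vert>L$}
\State $a:=\hd(g)$; \ $\omega:=\omega\pc a$; \ $g:=a^{-1}g$
\EndWhile
\If{$g\notin N$}
\State $a:=$ the element of $\AAA\cap gN$; \ $\omega:=\omega\pc a$; \ $g:=a^{-1}g$
\EndIf
\State \textbf{return} $\omega\pc\nu(g)$
\end{algorithmic}
\end{algo}

By Lemma~\ref{L:Relay}, each pass through the loop decreases~$\Vert g\Vert$ and leaves it positive. So $\nf(g)$ is well defined, and $\AAA\cup\BBB$ generates~$G$ as a monoid.

\begin{defi}
For $a,a'$ in~$\AAA$, the word $a\pc a'$ is \emph{normal} if we have $\Vert aa'\Vert>L$ and $\hd(aa')=a$. We define $\RRR$ to consist of~$\RRR_0$ and the \emph{main rules}
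\[
a\pc a'\to\nf(aa')\qquad\text{for all $a,a'$ in $\AAA$ such that $a\pc a'$ is not normal.}
\]
\end{defi}

The system~$\RRR$ is finite, its rules hold in~$G$, and its left-hand sides have length two.

\begin{lemm}
\label{L:Local}
Assume that $n\ge2$ holds and $a_i\pc a_{i+1}$ is normal for $1\le i<n$. Then we have $\Vert a_1\cdots a_n\Vert>L$ and $\hd(a_1\cdots a_n)=a_1$.
\end{lemm}

\begin{proof}
We use induction on~$n$, the case $n=2$ being the definition. Assume $n\ge3$ and put $v_i=a_1\cdots a_i$, with $v_0=1$. Then $v_1$ is a relay for $(v_0,v_2)$ and, by the induction hypothesis, $v_2$ is a relay for $(v_1,v_n)$. For $C$ convex, put $f_i=d(v_io,C)$. By~\eqref{E:Relay}, we have
\[
f_1\le\max(f_2,f_0-K)+2D\qquad\text{and}\qquad f_2\le\max(f_n,f_1-K)+2D.
\]
As $K>4D$ holds, substituting the second inequality in the first one gives
\[
f_1\le\max(f_n+4D,\ f_0-18D).
\]
For $C=\{v_no\}$, we have $f_n=0$ and $f_1>L$, whence $\Vert v_n\Vert=f_0>L$. For $C$ a half-space meeting $B_{v_0}$ and~$v_nZ$, we have $f_0\le20D$ and $f_n\le D$, whence $f_1\le5D$. So $(v_0,v_1,v_n)$ is straight. The domino rule gives $V(1,v_n)=V(1,v_2)$, whence $\hd(v_n)=\hd(v_2)=a_1$.
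\end{proof}

\begin{prop}
\label{P:Unique}
If an $\RRR$-irreducible word represents~$g$, then it is the word $\nf(g)$ returned by Algorithm~\ref{A:Normal}.
\end{prop}

\begin{proof}
The word has the form $a_1\pc\cdots\pc a_n\pc\nu(h)$ with each $a_i\pc a_{i+1}$ normal. For $n\le1$, the result is clear. For $n\ge2$, Lemma~\ref{L:Local} gives $\Vert g\Vert>L$ and $\hd(g)=a_1$. We remove~$a_1$ and use induction on~$n$.
\end{proof}

\section{Establishing termination, branching case}
\label{S:Term}

A main rule may increase the length of a word, as well as the length of the path it describes in~$X$. So the termination criteria for length-preserving normalizations~\cite{DGu} do not apply. We shall follow instead an auxiliary path whose length never increases (Subsection~\ref{SS:Anchor}), show that it becomes geodesic wherever rewriting goes on forever (Subsection~\ref{SS:Station}), and then apply the domino rule (Subsection~\ref{SS:First}).

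\subsection{Anchors and tokens}
\label{SS:Anchor}

\begin{defi}
An \emph{anchor} for an element~$v$ of~$G$ is a vertex~$s$ such that $\{s\}\cup v\im e_t$ has diameter at most~$\rho$ for some~$t$.
\end{defi}

Anchors for~$v$ exist and lie in~$vZ$, and the notion depends only on~$vN$.

\begin{lemm}
\label{L:Anchor}
Assume that $v$ is a relay for $(u,w)$, and that $s_u$ and~$s_w$ are anchors for $u$ and~$w$. Then $s_v=\pi_u(s_w)$ is an anchor for~$v$. It lies in $I(s_u,s_w)$, it differs from~$s_w$, and it satisfies $d(s_u,s_v)\ge19D$ and, for every convex set~$C$,
\begin{equation}
\label{E:Anchor}
d(s_v,C)\le\max\bigl(d(s_w,C),\,d(uo,C)-K\bigr).
\end{equation}
\end{lemm}

\begin{proof}
The image of $V(u,w)$ is $v\im e_t$ for some~$t$, so the first claim is Proposition~\ref{P:Encode}(iii), translated by~$w$. Next, $s_u$ lies in~$uZ$, hence in~$B_u$, whereas $s_w$ is outside~$B_u$. The other claims then follow from the properties of gates and Lemma~\ref{L:Greedy}.
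\end{proof}

Consider a sequence of $\RRR$-steps. With each word $\beta_0\pc a_1\pc\beta_1\pc\cdots\pc a_n\pc\beta_n$ in this sequence, we associate a list of $n+1$ \emph{tokens}, numbered from~$0$. Token number~$i$ carries the coset~$vN$, where $v$ is represented by the prefix that ends with~$\beta_i$, together with an anchor for~$v$. The anchors for the initial word are arbitrary. A token keeps its coset and its anchor for as long as it exists. We use the same letter~$v$ for a token and for an element of its coset, and write $s_v$ for its anchor.

An $\RRR_0$-step changes none of the cosets, and we keep the same list. Now consider a main step, which replaces $a_i\pc a_{i+1}$ with a word $c_1\pc\cdots\pc c_k\pc\nu(h)$. Let $u,v,w$ be the tokens numbered $i-1,i,i+1$. We call $v$ the \emph{middle token} of the step, and we update the list by the following \emph{operations}.
\begin{itemize}
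\item We delete~$v$.
\item For $k=0$, in which case $uN=wN$ holds, we also delete~$w$.
\item For $k\ge2$, we insert successively the tokens that follow $c_1,\dots,c_{k-1}$.
\end{itemize}
The two neighbours of a token at the time of its insertion are called its \emph{left} and \emph{right parents}. By Algorithm~\ref{A:Normal}, an inserted token is a relay for its two parents, and we give it the anchor provided by Lemma~\ref{L:Anchor}. An inserted token always counts as a new one, even if its coset has occurred before.

For a list with anchors $s_0,\dots,s_n$, put
\[
\Lambda=\sum_{i=1}^n\max\bigl(1,d_1(s_{i-1},s_i)\bigr).
\]

\begin{lemm}
\label{L:Length}
No operation increases~$\Lambda$. An operation that preserves~$\Lambda$ inserts or deletes a token~$v$ with two neighbours $u,w$, and we have then $s_v\in I(s_u,s_w)\setminus\{s_u,s_w\}$.
\end{lemm}

\begin{proof}
For insertions, this follows from Lemma~\ref{L:Anchor}. The first token is never deleted, and deleting the last one decreases~$\Lambda$. For the other deletions, use the triangle inequality for~$d_1$ and its equality case.
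\end{proof}

\subsection{The stationary regime}
\label{SS:Station}

Assume, for a contradiction, that the sequence of steps is infinite. By Lemma~\ref{L:Sort}, it contains infinitely many main steps. We measure time in operations, so that our statements also apply to the lists occurring in the course of a main step. We shall repeatedly discard an initial part of the sequence.

First, we may assume that $\Lambda$ is constant. A \emph{crossing} of a wall is a pair of consecutive tokens whose anchors are separated by that wall. By Lemma~\ref{L:Length}, the number of crossings of a given wall between two given tokens is constant for as long as both exist. Define the \emph{position} of a token to be the total number of crossings, for all walls, between the first token and it. The position of a token does not change, and it lies in $\{0,\dots,\Lambda\}$. When a token is inserted or deleted, its position is strictly between those of its neighbours.

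Call a token \emph{permanent} if it is never deleted. The first and last tokens are permanent. As a list contains at most $\Lambda+1$ tokens, there are finitely many permanent tokens, and we may assume that they are all present. Let $p,q$ be the leftmost pair of consecutive permanent tokens such that infinitely many main steps have their middle token between $p$ and~$q$. Tokens strictly between $p$ and~$q$ will be called \emph{inner}. Each inner token is eventually deleted. Discarding a further initial part, we may assume that no main step has its middle token to the left of~$p$, and that every inner token was inserted after $\Lambda$ became constant and $p,q$ were present.

\begin{lemm}
\label{L:Sweep}
Assume that $q$ has some property of tokens and that, from some time on, every newly inserted inner token has this property whenever its right parent does. Then, eventually, all inner tokens have the property.
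\end{lemm}

\begin{proof}
After the given time, consider the largest position of an inner token that lacks the property. A new such token has a smaller position than its right parent, which is inner and also lacks the property. So the largest position never increases. It decreases once the finitely many tokens that achieve it have been deleted, and this can only happen finitely often.
\end{proof}

\begin{lemm}
\label{L:Geod}
{\rm(i)} Each wall has at most one crossing between $p$ and~$q$.

{\rm(ii)} Eventually, every inner token~$v$ satisfies $\pi_p(s_v)=\pi_p(s_q)$.
\end{lemm}

\begin{proof}
Fix a half-space~$H$, put $f(x)=d(x,H)$, and let $\chi(v)$ be the number of crossings of its wall between $p$ and~$v$. Assume that $j$ satisfies $0\le j<\chi(q)$, that the tokens with $\chi(v)=j$ have their anchors outside~$H$, and that either $j\ge1$ holds or $H$ meets~$B_p$. By the \emph{block} we mean the set of inner tokens with $\chi(v)=j$. We claim that the block is eventually empty.

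Let $M$ be the current maximum of $f(s_v)$ on the block, with $M=0$ if the block is empty; otherwise $M$ is positive. Suppose that $v$ is inserted in the block, with parents $u,w$. There are three possibilities for~$u$. If it is in the block, we have $f(uo)\le M+D$. If $\chi(u)=j-1$ holds, then $s_u$ lies in~$H$ and we have $f(uo)\le D$. Otherwise, we have $u=p$ and $j=0$, whence $f(uo)\le K$. In all cases, \eqref{E:Anchor} gives
\[
f(s_v)\le\max\bigl(f(s_w),\,M-1,\,0\bigr).
\]
Moreover, either $w$ is in the block, or we have $\chi(w)=j+1$ and $f(s_w)=0$. So $M$ never increases. If its current value~$M_0$ is positive, Lemma~\ref{L:Sweep} applies to the property ``$v$ is not in the block, or $f(s_v)<M_0$ holds'', and $M$ eventually decreases. This proves the claim.

(i) Suppose that a wall has at least two crossings. Apply the claim with $j=1$ and $H$ the side containing~$s_p$. As $\chi$ goes from~$0$ to $\chi(q)\ge2$ by increments of at most one, the block is never empty, a contradiction.

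(ii) It suffices to show that, for each of the finitely many walls that cut~$B_p$, all inner anchors eventually lie on the side~$H$ containing~$s_q$. If $s_p$ lies in~$H$, this follows from~(i). Otherwise, it follows from~(i) and the claim with $j=0$.
\end{proof}

By~(i), if three tokens $u,v,w$ occur in this order from $p$ to~$q$, endpoints included, then $s_v$ lies in $I(s_u,s_w)$. We assume from now on that the conclusion of~(ii) holds, and put $c=\pi_p(s_q)$.

\begin{lemm}
\label{L:Straight}
Assume that $u$ is inner, and that $w$ lies to the right of~$u$ and is inner or equal to~$q$. Then $s_u$ lies in $I(c,s_w)$, and $(p,u,w)$ is straight.
\end{lemm}

\begin{proof}
We have $c=\pi_p(s_u)$, so a wall separating $s_u$ from~$c$ also separates~$s_u$ from~$s_p$, which lies in~$B_p$. As $s_u$ lies in $I(s_p,s_w)$, such a wall does not separate $s_u$ from~$s_w$. This proves the first claim.

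Let $H$ be a half-space that meets $B_p$ and~$wZ$. Then we have $d(s_w,H)\le2D$. As $c$ is also $\pi_p(s_w)$, \eqref{E:Greedy} gives $d(c,H)\le2D$. By Lemma~\ref{L:Convex}(iii), we deduce $d(s_u,H)\le2D$, whence $d(uo,H)\le3D$.
\end{proof}

\subsection{Stabilizing the first letter}
\label{SS:First}

Call a token \emph{leading} if its left parent is~$p$.

\begin{lemm}
\label{L:Leading}
{\rm(i)} A leading token remains the right neighbour of~$p$ for as long as it exists, and it is never a right parent.

{\rm(ii)} Leading tokens are inserted at arbitrarily late times.

{\rm(iii)} Eventually, every token~$w$ that is equal to~$q$, or is inner and not leading, satisfies $V(p,w)=V(p,q)$ and $d(p,w)>L$.
\end{lemm}

\begin{proof}
(i) A leading token~$v$ satisfies $d(p,v)\le21D\le L$, so nothing can be inserted between $p$ and~$v$.

(ii) Otherwise, from some time on, the right neighbour of~$p$ changes only through deletions, each of which increases its position. So it is eventually permanent, hence equal to~$q$. This contradicts the choice of $p$ and~$q$.

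(iii) Put $\delta=d(po,s_q)$. For $u$ inner, Lemmas~\ref{L:Straight} and~\ref{L:Greedy} give
\[
d(s_u,s_q)\le d(c,s_q)=\max(0,\delta-20D),
\]
whence $d(uo,s_q)-K\le\max(0,\delta-39D)$. Call a token~$v$ good if it is leading or satisfies
\begin{equation}
\label{E:Good}
V(p,v)=V(p,q)\qquad\text{and}\qquad d(s_v,s_q)\le\max(0,\delta-39D).
\end{equation}
The token~$q$ satisfies~\eqref{E:Good}. Let $v$ be a new inner token that is not leading, with parents $u,w$, and assume that $w$ is good. Then $u$ is inner and, by~(i), $w$ satisfies~\eqref{E:Good}. Lemma~\ref{L:Straight} and the domino rule give $V(p,v)=V(p,w)$. The inequality in~\eqref{E:Good} for~$v$ follows from~\eqref{E:Anchor} with $C=\{s_q\}$. So $v$ is good and, by Lemma~\ref{L:Sweep}, all inner tokens are eventually good.

After that time, let $w$ be inner and not leading. Its position is smaller than that of~$q$, so Lemma~\ref{L:Geod}(i) implies $s_w\ne s_q$. Thus \eqref{E:Good} gives $0<d(s_w,s_q)\le\delta-39D$. We deduce that $d(po,s_w)$ and~$\delta$ are at least~$39D$, so $d(p,w)$ and $d(p,q)$ are at least~$38D$. If no such~$w$ ever occurs, then by~(ii) some leading token has right parent~$q$, and $d(p,q)>L$ holds in this case too.
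\end{proof}

\begin{prop}
\label{P:Term}
The system $\RRR$ is terminating.
\end{prop}

\begin{proof}
We continue with the infinite sequence above. The number~$i$ of the token~$p$ in the list is constant. Let $\omega$ be the prefix $\beta_0\pc a_1\pc\cdots\pc a_i\pc\beta_i$ of the current word. We first show that $\omega$ is eventually constant.

A main step can modify~$\omega$ only if $k=0$ holds and its three tokens have the form $p,v,w$. In this case we have $pN=wN$, whence $d(s_p,s_v)\le d(s_p,s_w)\le2D$. On the other hand, if $u$ is the left parent of~$v$, then $s_u$ lies in $I(s_p,s_v)$, and Lemma~\ref{L:Anchor} gives $d(s_p,s_v)\ge d(s_u,s_v)\ge19D$. So no main step modifies~$\omega$. Every modification of~$\omega$ is therefore an $\RRR_0$-step inside~$\omega$, or the loss of its last letter through a rule~\eqref{E:Sort} applied to that letter and~$a_{i+1}$. By Lemma~\ref{L:Sort}, there are finitely many modifications.

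So we may assume that $\omega$ is constant and that the conclusion of Lemma~\ref{L:Leading}(iii) holds. Let $g$ be the element represented by~$\omega$; it lies in~$pN$. By Lemma~\ref{L:Leading}(ii), a leading token~$v$ is inserted at some later time. If $w$ is its right parent, the letter that follows~$\omega$ after this step is $a=\hd(g^{-1}w)$. As $\omega$ is constant, this letter does not change while $v$ exists.

Now $v$ is inner, so it is eventually deleted. Since its left neighbour~$p$ is permanent, this happens in a main step of which $v$ is the middle token. That step rewrites a word $a\pc a'$, and the right neighbour~$w'$ of~$v$ at that time has coset $gaa'N$. Neither $w$ nor~$w'$ is leading, so Lemma~\ref{L:Leading}(iii) gives $\Vert aa'\Vert=d(p,w')>L$ and
\[
V(1,aa')=g^{-1}\cdot V(p,w')=g^{-1}\cdot V(p,w)=V(1,g^{-1}w).
\]
Hence we have $\hd(aa')=a$. So $a\pc a'$ is normal, and no rule applies to it. This contradiction shows that no infinite sequence of steps exists.
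\end{proof}

Propositions~\ref{P:Unique} and~\ref{P:Term} show that $\RRR$ is a local system for~$G$. We have proved:

\begin{prop}
\label{P:Branch}
Assume that $G$ has a branching action on a locally finite CAT(0) cube complex, and that every subgroup of finite index in a vertex stabilizer admits a local system. Then $G$ admits a local system.
\end{prop}

\section{Constructing rewriting systems, general case}
\label{S:General}

It remains to find branching actions. We first set aside the groups with an infinite centre (Subsection~\ref{SS:Centre}), next apply rank rigidity (Subsection~\ref{SS:Rank}), and then conclude by induction (Subsection~\ref{SS:Main}). Below, $\partial X$ is the visual boundary for the CAT(0) metric, and a proper cocompact action is called \emph{geometric}.

\subsection{Groups with an infinite centre}
\label{SS:Centre}

Both points of the next lemma are variants of classical arguments.

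\begin{lemm}
\label{L:Centre}
Assume that $G$ acts geometrically on a CAT(0) cube complex~$X$.

{\rm(i)} If $G$ fixes a point of~$\partial X$, then its centre is infinite.

{\rm(ii)} If the centre of~$G$ is infinite, then $G$ has a subgroup of finite index of the form $N\times\ZZ$, where $N$ acts geometrically on a CAT(0) cube complex of dimension smaller than $\dim X$.
\end{lemm}

\begin{proof}
(i) Let $S$ be a finite generating set of~$G$, and let $\xi$ be a geodesic ray representing the fixed point. The elements of~$S$ have bounded displacement along~$\xi$. Choose $g_n$ in~$G$ so that the points $g_n^{-1}\xi(n)$ stay in a compact set. By properness, the tuple $(g_n^{-1}sg_n)_{s\in S}$ takes finitely many values. So it is the same for infinitely many distinct elements~$g_n$, and the corresponding elements $g_ng_{n'}^{-1}$ are central.

(ii) The centre is finitely generated~\cite[Corollary~II.7.6]{BH}, so it contains an element~$z$ of infinite order. This element is a hyperbolic isometry. After replacing it with a power, we have $zH\subsetneq H$ for some half-space~$H$, see~\cite[Section~2]{CS}. Let $N$ be the stabilizer of~$H$. It acts geometrically on the hyperplane bounding~$H$, which is a CAT(0) cube complex of smaller dimension, and $N$ and~$z$ generate a direct product $N\times\langle z\rangle$.

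The sets $z^iH\setminus z^{i+1}H$ partition~$X$. As $z$ is central, $d_1(x,z^{-1}x)$ is bounded independently of~$x$. For $x$ in $H\setminus zH$, the vertex $z^{-1}x$ lies outside~$H$, so $x$ is at bounded distance from the hyperplane. Hence $N\times\langle z\rangle$ has finitely many orbits of vertices, and it has finite index in~$G$.
\end{proof}

\subsection{Recognizing branching actions}
\label{SS:Rank}

A cube complex is \emph{irreducible} if it is not a nontrivial product. A cocompact action is \emph{essential} if no half-space lies in a bounded neighbourhood of its complement. We shall use the following results of Caprace and Sageev.

\begin{prop}[{\cite[Propositions~2.6, 3.5 and~5.1, Flipping Lemma, Double Skewering Lemma]{CS}}]
\label{P:CS}
Assume that $G$ acts cocompactly on an unbounded, locally finite CAT(0) cube complex~$X$.

{\rm(i)} If the action is geometric, then $G$ acts geometrically and essentially on an unbounded CAT(0) cube complex of dimension at most $\dim X$.

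{\rm(ii)} The complex~$X$ is a finite product of irreducible complexes, and a subgroup of finite index in~$G$ preserves this decomposition and acts on each factor.

{\rm(iii)} Assume that $X$ is irreducible, and that the action is essential and has no fixed point in~$\partial X$. Then $X$ has two strongly separated half-spaces. For all half-spaces $H'\subseteq H$, some~$g$ in~$G$ satisfies $gH\subsetneq H'$. For every half-space~$J$, some~$g$ in~$G$ satisfies $gJ^c\subsetneq J$.
\end{prop}

\begin{lemm}
\label{L:Rank}
Assume that $G$ acts cocompactly and essentially on an unbounded, locally finite, irreducible CAT(0) cube complex~$X$, and that no subgroup of finite index fixes a point of~$\partial X$. Then the action is branching.
\end{lemm}

\begin{proof}
By Proposition~\ref{P:CS}(iii), there are half-spaces $H'\subseteq H_0$ such that $H_0^c$ and~$H'$ are strongly separated, and there is $\tau$ in~$G$ satisfying $\tau H_0\subsetneq H'$. Then Definition~\ref{D:Branch}(i) holds.

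The set $H_0\setminus H_1$ is infinite. Indeed, otherwise $\langle\tau\rangle$ would act geometrically on~$X$, so $\partial X$ would consist of two points, both fixed by a subgroup of index at most two. Hence infinitely many walls cut $H_0\setminus H_1$. None of them cuts $H_{-1}^c$ or~$H_2$, and only finitely many separate these two half-spaces. So one of them bounds a half-space~$J$ included in $H_{-1}\setminus H_2$. Choose $g$ satisfying $gJ^c\subseteq J$. Then $\tau gH_2$ and $\tau gH_{-1}^c$ are included in $H_0\setminus H_3$, which gives Definition~\ref{D:Branch}(ii).
\end{proof}

\subsection{The main result}
\label{SS:Main}

\begin{prop}
\label{P:Main}
Assume that a group~$G$ acts properly and cocompactly on a CAT(0) cube complex~$X$. Then $G$ admits a finite complete rewriting system in which all left-hand sides have length two.
\end{prop}

\begin{proof}
We use induction on $\dim X$. By Lemma~\ref{L:Ext}, we may assume that $G$ is infinite, which disposes of dimension zero, and we may replace~$G$ with a subgroup of finite index. If some subgroup of finite index has an infinite centre, the result follows from Lemma~\ref{L:Centre}(ii), the induction hypothesis, and Lemma~\ref{L:Ext}. So assume that all these subgroups have a finite centre.

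By Proposition~\ref{P:CS}(i) and~(ii), we may assume that the action is essential and that $X$ is a product $X_1\times Y$, where $G$ acts on both factors, $X_1$ is irreducible and unbounded, and $Y$ is possibly a point. The complex~$X_1$ is locally finite, and the action of~$G$ on it is cocompact and essential. By Lemma~\ref{L:Centre}(i), no subgroup of finite index fixes a point of~$\partial X$, hence none fixes a point of~$\partial X_1$. By Lemma~\ref{L:Rank}, the action on~$X_1$ is branching.

Let $x$ be a vertex of~$X_1$. Two cubes of $\{x\}\times Y$ that lie in one $G$-orbit lie in one orbit of the stabilizer of~$x$. So this stabilizer acts geometrically on~$Y$, and so do its subgroups of finite index. As we have $\dim Y<\dim X$, these groups admit local systems by the induction hypothesis. Proposition~\ref{P:Branch} now provides a local system for~$G$.
\end{proof}

\begin{coro}
Every group commensurable with one of the following groups admits a finite complete rewriting system:

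{\rm(i)} the fundamental group of a compact nonpositively curved cube complex;

{\rm(ii)} a finitely generated right-angled Artin or Coxeter group;

{\rm(iii)} a cocompact lattice in a finite product of automorphism groups of regular locally finite trees, for instance one of the simple groups of~\cite{BM}.
\end{coro}

\begin{proof}
These groups are cubulated, and so are their subgroups of finite index. Apply Proposition~\ref{P:Main} and Lemma~\ref{L:Ext}.
\end{proof}

\subsection{Further questions}

Proposition~\ref{P:Main} answers the question about subgroups of finite index for all virtually cubulated groups, but we do not settle it for arbitrary groups. A natural next case is that of the vertex groups of Garside groupoids, where heads and domino rules are available. What is missing there is a counterpart of Proposition~\ref{P:Encode}, whose proof depends on walls and strong separation. Also, our alphabets are very large, and we have not estimated the number of steps. It would be interesting to know whether every cubulated group admits a finite complete rewriting system in which the length of each sequence of steps is polynomially bounded in the length of the initial word.

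\begin{thebibliography}{99}

\bibitem{BC} J.~Behrstock and R.~Charney, \emph{Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann. 352 (2012), 339--356.

\bibitem{BH} M.R.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{BHH} M.~Brittenham, S.~Hermiller, and D.~Holt, \emph{Algorithms and topology of Cayley graphs for groups}, J. Algebra 415 (2014), 112--136.

\bibitem{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem{Can} J.W.~Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984), 123--148.

\bibitem{CS} P.-E.~Caprace and M.~Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011), 851--891.

\bibitem{Che} V.~Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

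\bibitem{DG} P.~Dehornoy and V.~Gebhardt, \emph{Algorithms for Garside calculus}, J. Symbolic Comput. 63 (2014), 68--116.

\bibitem{DGu} P.~Dehornoy and Y.~Guiraud, \emph{Quadratic normalization in monoids}, Internat. J. Algebra Comput. 26 (2016), 935--972.

\bibitem{GL} R.D.~Gray and M.~Linton, \emph{Finite complete rewriting systems for graphs of free groups with applications to free-by-cyclic, one-relator, and three-manifold groups}, arXiv:2607.07496.

\bibitem{GS} J.R.J.~Groves and G.C.~Smith, \emph{Soluble groups with a finite rewriting system}, Proc. Edinburgh Math. Soc. 36 (1993), 283--288.

\bibitem{HM1} S.~Hermiller and J.~Meier, \emph{Algorithms and geometry for graph products of groups}, J. Algebra 171 (1995), 230--257.

\bibitem{HM2} S.~Hermiller and J.~Meier, \emph{Artin groups, rewriting systems and three-manifolds}, J. Pure Appl. Algebra 136 (1999), 141--156.

\bibitem{HS} S.~Hermiller and M.~Shapiro, \emph{Rewriting systems and geometric three-manifolds}, Geom. Dedicata 76 (1999), 211--228.

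\bibitem{NR} G.A.~Niblo and L.D.~Reeves, \emph{The geometry of cube complexes and the complexity of their fundamental groups}, Topology 37 (1998), 621--633.

\bibitem{PW} S.J.~Pride and J.~Wang, \emph{Subgroups of finite index in groups with finite complete rewriting systems}, Proc. Edinburgh Math. Soc. 43 (2000), 177--183.

\bibitem{Sag} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995), 585--617.

\end{thebibliography}

\end{document}
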